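\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\co}{\mathcal O}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\LH}{\mathcal L_{\mathrm{Heeg}}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{BigThm}{Theorem}
\newtheorem{BigCor}[BigThm]{Corollary}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\numberwithin{equation}{section}

\begin{document}

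\title{Nonvanishing of $p$-adic heights of Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cornut and Vatsal proved that Heegner points of large $p$-power conductor on
an elliptic curve over $\Q$ have infinite order. For a curve without complex
multiplication and any odd prime $p$, we prove that infinitely many character
components of these points have nonzero cyclotomic $p$-adic height. At good
ordinary primes it follows that the $\Lambda$-adic height of Heegner points is
nonzero, and that Schneider's nondegeneracy conjecture holds for all but
finitely many characters in at least one branch of the ring class tower.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ without complex multiplication, with
newform $f=\sum a_nq^n$. Fix an odd prime $p$ and write the conductor of $E$ as
$N=N_0p^e$ with $p\nmid N_0$. Let $K$ be an imaginary quadratic field of
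discriminant $-D$ in which every prime dividing $N_0$ splits. The prime $p$ may
be split, inert or ramified in $K$.

Put $\co_n=\Z+p^n\co_K$. Let $K_n$ be the ring class field of $\co_n$, and set
$G_n=\Gal(K_n/K)$ and $G_\infty=\varprojlim G_n$. Choose an ideal $\mathfrak N$
with $\co_K/\mathfrak N\cong\Z/N_0\Z$, and a nonconstant $\Q$-morphism
$\pi:X_0(N)\to E$ taking the cusps to $0$. For $n\ge e$ the cyclic $N$-isogeny
$$
\C/\co_n\longrightarrow\C/(\mathfrak N\cap\co_{n-e})^{-1}
$$
is a point of $X_0(N)$, whose image under $\pi$ is the Heegner point
$P_n\in E(K_n)$. Let $\langle\ ,\ \rangle$ be a cyclotomic $p$-adic height
pairing on $E(\Qb)$. Such a pairing depends on a choice at $p$, recalled in
\S\ref{ss:heights}, and there is a canonical choice when $E$ has good ordinary
reduction. For a character $\chi:G_\infty\to\Qb_p^\times$ of conductor $p^n$,
$n>e$, define
$$
P_\chi=\sum_{\sigma\in G_n}\chi(\sigma)^{-1}P_n^\sigma,
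\qquad h(\chi)=\langle P_\chi,P_{\chi^{-1}}\rangle .
$$

The N\'eron--Tate height is positive definite, so in a complex Gross--Zagier
formula such as that of \cite{howard-twisted} the derivative vanishes exactly
when the Heegner point does. For $p$-adic heights the corresponding assertion is
a case of Schneider's conjecture \cite{schneider}. In particular the theorems of
Cornut \cite{cornut} and Vatsal \cite{vatsal2} on the nonvanishing of $P_\chi$
do not show that any $h(\chi)$ is nonzero.

The group $G_\infty$ is the product of its finite torsion subgroup $\Delta$ and
a copy of $\Z_p$. By a \emph{branch} we mean the set of finite order characters
of $G_\infty$ with a given restriction to $\Delta$. The Frobenius elements of
the primes of $K$ which divide $D$ but not $p$ have order at most $2$. Let
$\Delta_0\subset\Delta$ be the subgroup they generate.

\begin{BigThm}\label{thmA}
For every cyclotomic $p$-adic height and every character $\delta$ of
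$\Delta_0$, there are infinitely many finite order characters $\chi$ of
$G_\infty$ such that $\chi|_{\Delta_0}=\delta$ and $h(\chi)\neq0$.
\end{BigThm}

If $h(\chi)\ne0$ then $P_\chi$ and $P_{\chi^{-1}}$ are nonzero, and by
\cite{nekovar} the $\chi$ and $\chi^{-1}$ eigenspaces of $E(K_n)\otimes\Qb_p$
are lines. The height pairing between these eigenspaces is then nondegenerate.

Now suppose that $E$ has good ordinary reduction at $p$, and use the canonical
height. Let $\alpha$ be the unit root of $T^2-a_pT+p$. There is an element
$\LH\in\Z_p[[G_\infty]]\otimes\Q$, the $\Lambda$-adic height of Heegner points,
whose value at a character of conductor $p^n$, $n\geq2$, is
$2\alpha^{-2n}h(\chi)$. It was studied by Perrin-Riou \cite{perrin-riou},
Mazur--Rubin \cite{mazur-rubin} and Howard \cite{howard-iwasawa}.

\begin{BigThm}\label{thmB}
Assume that $E$ has good ordinary reduction at $p$. Then $\LH\neq0$. More
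precisely, every character of $\Delta_0$ extends to a character of $\Delta$ on
whose branch $h(\chi)\neq0$ for all but finitely many $\chi$. In particular the
canonical height pairing on $E(K_n)$ has rank at least
$[K_n:K]/[\Delta:\Delta_0]-O(1)$.
\end{BigThm}

The two-variable $p$-adic $L$-function of $E$ over $K$ has an expansion
$\mathcal L_{f,0}+\mathcal L_{f,1}(\gamma_0-1)+\cdots$ in the cyclotomic
variable, with coefficients in $\Z_p[[G_\infty]]\otimes\Q$. The sign in the
functional equation forces $\mathcal L_{f,0}=0$.

\begin{BigCor}\label{corC}
Assume in addition that $p$ splits in $K$ and that $D\neq3$ is odd. Then
$\mathcal L_{f,1}\neq0$. For all but finitely many $\chi$ in the branches of
Theorem \ref{thmB}, the cyclotomic $p$-adic $L$-function of $E/K$ twisted by
$\chi$ has a simple zero at the center. Its order of vanishing thus equals the
dimension of the $\chi$-eigenspace of the Mordell--Weil group.
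\end{BigCor}

\begin{BigCor}\label{corD}
Assume that $E$ has good ordinary reduction at $p$, and that either
\begin{enumerate}
\item the class group of $K$ is killed by $2$, and $p=3$ splits or $p\ge5$
ramifies in $K$, or
\item $(K,p)$ is $(\Q(i),5)$ or $(\Q(\sqrt{-3}),7)$.
\end{enumerate}
Then $h(\chi)\ne0$ for all but finitely many finite order characters of
$G_\infty$. In particular the $\Lambda$-adic height is nonzero on the
anticyclotomic $\Z_p$-extension.
\end{BigCor}

\begin{Rem}
One expects the conclusion of Corollary \ref{corD} for all $K$ and $p$, and we
do not prove this. When $\Delta\neq\Delta_0$ we cannot prescribe the branch in
Theorem \ref{thmB}, because the elements of $\Delta$ outside $\Delta_0$ are not
induced by a fixed Hecke correspondence.
\end{Rem}

For elliptic curves with complex multiplication, generic nonvanishing in the
anticyclotomic tower was deduced by Rubin \cite{agboola-howard} from a
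transcendence theorem of Bertrand \cite{bertrand}. Burungale and Disegni
\cite{burungale-disegni} treat CM abelian varieties by means of Katz $p$-adic
$L$-functions. At supersingular primes nontriviality of the height is known for
a different reason, see \cite{kobayashi}. For ordinary curves without complex
multiplication, nonvanishing of the $\Lambda$-adic regulator appears as a
hypothesis in \cite{howard-iwasawa} and has been checked numerically in examples
\cite{BCS}. We know of no earlier general result in this case.

The proof is a first moment calculation. Fix a Dirichlet character $\psi$ of
conductor $p^m$ and let $n$ grow. We pair a Heegner point of conductor $p^n$ with
its conjugates over $K_{n-m}$ and sum with weights given by $\psi$. All of these
pairs of points come from a single modular curve, independent of $n$. After
applying a polynomial in the Hecke correspondence $U$ at $p$, the sum takes the
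form $(U^k\rho)(Z)$. Here $\rho$ is a fixed overconvergent modular function, $Z$
is a fixed CM cycle, and $k$ grows with $n$. If this vanishes for all $k$, then
every spectral component of $\rho$ vanishes on $Z$. For almost all $\psi$ the
component with eigenvalue $p$ is Eisenstein, and its main term is made of three
linear forms in $p$-adic logarithms of algebraic numbers. The archimedean
counterparts of these are nonzero values of complex $L$-functions at $s=1$, so
the Baker--Brumer theorem applies.

Several ingredients have earlier sources. Extracting an Eisenstein main term
from a sum over CM points of conductor $p^n$ is Vatsal's method in the definite
case \cite{vatsal1}. First moments of N\'eron--Tate heights are computed in
\cite{ricotta-vidick,templier}. Trivializing a pull-back of the Poincar\'e bundle
in order to write a global height as a local analytic function is the idea of
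quadratic Chabauty \cite{BBM,edixhoven-lido}. The $p$-depleted primitive of $f$
is used as in \cite{BDP}. Finally, the cycles on which we evaluate functions with
nebentypus $\psi^2$ are of the kind introduced in \cite{howard-twisted}, for the
character $\psi\circ\Nm_{K/\Q}$, and our Eisenstein period is a variant of the one
in \cite[\S4.5]{howard-twisted}.

\subsection{Notation and conventions}\label{notation}

Fix embeddings $\Qb\to\Qb_v$ for all places $v$ of $\Q$, where $\Qb_\infty=\C$.
Let $\log_p$ be the logarithm with $\log_pp=0$. Define $l_v$ on $\Qb_v^\times$ by
$$
l_\infty(x)=\log|x|,\qquad l_p(x)=\log_px,\qquad
l_\ell(x)=-\ord_\ell(x)\log_p\ell\quad(\ell\ne p).
$$
Write
$$
\bn(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad
\bar\bn(x)=\begin{pmatrix}1&\\x&1\end{pmatrix},\qquad
\bt(y)=\begin{pmatrix}y&\\&1\end{pmatrix}.
$$
Dirichlet characters take values in $\Qb$, and are viewed as characters of
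$\widehat\Z^\times=\A_f^\times/\Q_{>0}$. For such a character $\mu$ and a prime
$\ell$, we write $\mu_\ell$ for its value on $\ell\in\Q_\ell^\times$.

For each nontrivial character $\kappa$ modulo $N_0$ choose a prime
$\ell_\kappa\nmid Np$ which splits in $K$ and satisfies
$\kappa_{\ell_\kappa}\neq1$ and $a_{\ell_\kappa}\neq0$. We take these primes to be
distinct. They exist because $D$ is prime to $N_0$, and because the primes with
$a_\ell=0$ have density zero \cite{serre-cheb}. Let $S$ be their product, let $R$
be the product of the primes other than $p$ dividing $D$, and set $M=N_0SR$.

The letter $\psi$ always denotes an even Dirichlet character of conductor $p^m$
with $m\ge\max(2,e)$. Thus $\psi^2$ also has conductor $p^m$, and $\psi_p=1$.
\emph{Almost all} means all but finitely many. A prime $\ell\neq p$ generates an
open subgroup of $\Z_p^\times$, so for any number $x$
\begin{equation}\label{generic}
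\psi_\ell\neq x\quad\text{for almost all }\psi .
\end{equation}
We discard once and for all the finitely many $\psi$ for which
$(\psi\kappa)_\ell^2=1$ for some $\ell\mid M$ and some $\kappa$ modulo $N_0$.

\begin{Lem}\label{baker}
Let $x_i\in\Qb^\times$ and $\gamma_i\in\Qb$ be finitely many numbers such that
$\sum\gamma_i\ord_px_i=0$ and $\sum\gamma_i\log|x_i|\neq0$. Then
$\sum\gamma_i\log_px_i\neq0$.
\end{Lem}

\begin{proof}
By the first hypothesis, the element $\sum\gamma_i\otimes x_i$ of
$\Qb\otimes\Qb^\times$ can be written as $\sum\gamma'_k\otimes y_k$, where the
$y_k$ are multiplicatively independent and $\ord_py_k=0$. By the second, some
$\gamma'_k$ is nonzero. The $\log_py_k$ are linearly independent over $\Q$, and
hence over $\Qb$ by Brumer's theorem \cite{brumer}.
\end{proof}

\section{Heights and CM points}

\subsection{Height pairings}\label{ss:heights}

We follow Mazur and Tate \cite{mazur-tate}. Let $\mathcal P$ be the Poincar\'e
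biextension of $E\times E$ by $\mathbb G_m$, and identify $\mathbb G_m$-torsors
with line bundles. A \emph{splitting} at $v$ is a function $\lambda_v$ on
$\mathcal P(\Qb_v)$ which is additive for both group laws and satisfies
$\lambda_v(xs)=l_v(x)+\lambda_v(s)$ for $x\in\Qb_v^\times$. We use the following
splittings.
\begin{enumerate}
\item For $\ell\neq p$, $\lambda_\ell$ is N\'eron's splitting. The biextension
extends to the identity component of the N\'eron model, and $\lambda_\ell$
vanishes on the integral points of this extension.
\item $\lambda_\infty$ is the unique continuous real splitting. On the universal
cover $\C\times\C$ the biextension has a holomorphic trivialization
$\varsigma_\infty$ with
$\lambda_\infty(\varsigma_\infty(z,w))=c_\infty\mathrm{Re}(z\bar w)$, where
$c_\infty\neq0$.
\item At $p$ we choose a closed disc $\mathbb D$ about the origin which is a
subgroup of $E$, and an analytic trivialization $\varsigma_p$ of the biextension
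over $\mathbb D\times\mathbb D$, defined over a finite extension of $\Q_p$. Every
point of $E(\Qb_p)$ has a nonzero multiple in $\mathbb D$, so there is a unique
$\Qb_p$-valued splitting $\lambda_p$ which vanishes on the image of
$\varsigma_p$.
\end{enumerate}
If $P,P'$ and a point $s$ of $\mathcal P$ above $(P,P')$ are defined over a number
field $F$, set
\begin{equation}\label{height}
\langle P,P'\rangle=\frac1{[F:\Q]}\sum_{v<\infty}\ \sum_{\iota:F\to\Qb_v}
\lambda_v(\iota s).
\end{equation}
This is independent of $s$ and $F$, bilinear, and Galois invariant. By a
\emph{cyclotomic $p$-adic height} we mean any pairing obtained in this way.
Near the origin two choices of $\varsigma_p$ differ by
$\exp(c\log_EP\log_EP')$, which accounts for the usual choice of a splitting of
the Hodge filtration. At a good ordinary prime the biextension has a unique
trivialization over the formal group, defined over $\Z_p$, and this gives the
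canonical height.

Let $\omega$ be a N\'eron differential and write $\pi^*\omega=c_\pi f\,dq/q$.
Replacing $\pi$ by a multiple only rescales $h(\chi)$. We may therefore assume
that $\pi$ is a multiple, by the orders of all the geometric component groups of
$E$, of another parametrization. We may also assume that $c_\pi$ is an integer so
divisible by $p$ that $\exp_E$ maps the disc $|x|\le|c_\pi|_p$ into a disc
strictly smaller than $\mathbb D$.

\subsection{Modular curves}

Let $\mathcal U_p\subset\GL_2(\Z_p)$ consist of the matrices whose lower left
entry is divisible by $p^{2m}$ and whose diagonal entries are congruent modulo
$p^m$. For $M'\mid M$ let $\mathcal U_0(M')\subset\prod_{\ell\ne p}\GL_2(\Z_\ell)$
be the usual congruence subgroup. Let $X_{M'}$ be the compact modular curve over
$\Q$ of level $\mathcal U_0(M')\mathcal U_p$, and put $X=X_M$. Its complex points
are written $[z,g]$, with $z$ in the extended upper half plane and
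$g\in\GL_2(\A_f)$. The elliptic curve attached to $[z,g]$ has period lattice
$\{cz+d:(c,d)\in\Q^2,\ (c,d)g\in\widehat\Z^2\}$. The center of $\GL_2(\A_f)$ acts
trivially.

The curve $X_{M'}$ has two geometric components, distinguished by the class of
$\det g$ in $\Z_p^\times/(\Z_p^\times)^2$. Each is the modular curve of
$\Gamma_0(M'p^{2m})\cap\Gamma_1(p^m)$. The elements $\bt(u)$ with
$u\in\Z_p^\times$, and $\bn(x)$ with $x\in p^{-m}\Z_p$, normalize $\mathcal U_p$.
They act on the right by automorphisms defined over $\Q$, and $\bt(u^2)$ acts on
each component as a diamond operator. The correspondence
$$
Ux=\sum_{j=0}^{p-1}x\,\bn(j)\bt(p),
$$
with matrices placed at $p$, preserves the components and commutes with
$\bt(u)$. On functions it acts as $pU_p$. If $dM'\mid M$, right multiplication by
$\prod_{\ell\mid d}\bt(\ell^{-\ord_\ell d})$, the $\ell$th factor being placed at
$\ell$, defines a degeneracy map $V_d:X\to X_{M'}$.

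A \emph{$\psi$-function} is a function $\rho$ with
$\rho(x\bt(u))=\psi(u)\rho(x)$. Let
$$
(e_\psi\rho)(x)=\int_{\Z_p^\times}\psi(u)^{-1}\rho(x\bt(u))\,du
$$
be the projection to $\psi$-functions. Since $\psi^2\neq1$, it kills every
function invariant under all $\bt(u^2)$. In particular it kills functions which
are constant on the geometric components.

View $\pi$ as a morphism on $X$, and for $d\mid SR$ define morphisms $X\to E$ by
$$
\varphi=p\,\pi-\sum_{j=0}^{p-1}\pi\circ\bn(j/p),\qquad
\varphi_d=\varphi\circ\bn(p^{-m})\circ V_d .
$$
They are defined over $\Q$ and take the cusps to $0$. The morphism $\varphi$
factors through $X_{N_0}$ and is invariant under every $\bt(u)$, and $\varphi_d$
factors through $X_{N_0d}$. Put
$$
H_d(x)=\langle\varphi(x),\varphi_d(x)\rangle,\qquad x\in X(\Qb).
$$

\subsection{CM points}

As $p$ is odd we can write $\co_K=\Z+\Z\theta$ with $\mathrm{Im}\,\theta>0$ and
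$p\nmid\Nm\theta$. Identify $\Q^2$ with $K$ by $(c,d)\mapsto c\theta+d$. This
embeds $K$ in $M_2(\Q)$, with
$\theta\mapsto\left(\begin{smallmatrix}\mathrm{Tr}\,\theta&-\Nm\theta\\1&0
\end{smallmatrix}\right)$. Choose $g^p\in\prod_{\ell\ne p}\GL_2(\Z_\ell)$ so that
$g_\ell^{-1}\co_{K,\ell}g_\ell$ is diagonal for $\ell\mid N_0S$ and upper
triangular modulo $\ell$ for $\ell\mid R$. At $\ell\mid N_0$ we order the two
factors in accordance with $\mathfrak N$. For $n\geq2m$ set
$$
g_n=g^p\,\bt(p^n)_p,\qquad x_n=[\theta,g_n].
$$
By Shimura reciprocity, $\Gal(K^{\mathrm{ab}}/K)$ acts on $x_n$ through left
multiplication of $g_n$ by $\A_{K,f}^\times$.

\begin{Lem}\label{CM}
Let $n\ge2m$.
\begin{enumerate}
\item The point $x_n$ is defined over $K_n$, and $\pi(x_n)$ is a $G_n$-conjugate
of $P_n$.
\item For $1\le k\le m$, the conjugates of $x_n$ over $K_{n-k}$ are the points
$x_n\bn(j/p^k)$ with $j$ modulo $p^k$.
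\item $Ux_n$ is the sum of the conjugates of $x_{n+1}$ over $K_n$.
\item If $dM'\mid M$ then $V_dx_n=x_n^{\Fr_d}$ on $X_{M'}$. Here
$\Fr_d=\prod\Fr_\ell^{\ord_\ell d}$, and $\Fr_\ell\in G_\infty$ is the Frobenius
of a suitable prime of $K$ above $\ell$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $y\in\Z_p$ we have
$$
\bt(p^n)^{-1}(1+y\theta)\bt(p^n)=
\begin{pmatrix}1+y\,\mathrm{Tr}\,\theta&-y\Nm\theta\,p^{-n}\\yp^n&1\end{pmatrix}.
$$
If $y=p^{n-k}y'$ with $0\le k\le m$ and $y'\in\Z_p$, this matrix lies in
$\bn(-y'\Nm\theta/p^k)\,\mathcal U_p$. The case $k=0$ shows that $x_n$ is defined
over $K_n$, and the other cases give (b). At $p$ the period lattice of $x_n$ is
$p^{-n}\theta\co_{n,p}$, and its level subgroup of order $p^k$, $k\le 2m$, is
$p^{-n}\theta\co_{n-k,p}/p^{-n}\theta\co_{n,p}$. This gives the rest of (a). Part
(c) follows from (b) and the identity
$\bt(p^n)\bn(j)\bt(p)=\bt(p^{n+1})\bn(j/p)$. For (d), the matrix $\bt(\ell)^{-1}$
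lies in $g_\ell^{-1}K_\ell^\times g_\ell$ when $\ell\mid N_0S$. When $\ell\mid R$
it lies in $g_\ell^{-1}\varpi^{-1}g_\ell\GL_2(\Z_\ell)$, where $\varpi$ is a
uniformizer of $K_\ell$.
\end{proof}

Define a $\Q$-rational divisor on $X$ by
$Z_n=\sum_{\sigma\in\Gal(K_n/\Q)}x_n^\sigma$. Functions are evaluated on divisors
by linearity. The lemma gives
\begin{equation}\label{Zrelations}
UZ_n=Z_{n+1},\qquad V_dZ_n=Z_n\ \text{ on }X_{M'} .
\end{equation}

\begin{Prop}\label{vanishing}
Let $n\geq2m$, and suppose that $h(\chi)=0$ for all $\chi$ of conductor $p^n$ with
$\chi|_{\Delta_0}=\delta$. Then for every $d\mid S$, every point $x$ of $Z_n$ and
every $u\in\Z_p^\times$,
$$
\sum_{d'\mid R}\delta(\Fr_{d'})\,H_{dd'}(x\bt(u))=0 .
$$
\end{Prop}

\begin{proof}
By Galois invariance we may take $x=x_n$. By Lemma \ref{CM}, the point
$P^\circ=\varphi(x_n\bt(u))$ is a conjugate of
$pP_n-\mathrm{Tr}_{K_n/K_{n-1}}P_n$. It is therefore a linear combination of the
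$P_\chi$ with $\chi$ of conductor exactly $p^n$. The same lemma shows that
$\varphi_{dd'}(x_n\bt(u))$ is the image of $P^\circ$ under $\tau\Fr_d\Fr_{d'}$, for
some $\tau\in G_n$ depending only on $u$ and $n$. The operator
$$
\sum_{d'\mid R}\delta(\Fr_{d'})\Fr_{d'}=\prod_{\ell\mid R}
\big(1+\delta(\Fr_\ell)\Fr_\ell\big)
$$
kills $P_\chi$ unless $\chi|_{\Delta_0}=\delta$. Also
$\langle P_\chi,P_{\chi'}\rangle=0$ unless $\chi\chi'=1$. As $\delta=\delta^{-1}$,
the sum in the statement is a linear combination of the heights assumed to
vanish.
\end{proof}

\section{Local height functions}

\subsection{Trivializing the Poincar\'e bundle}

Correspondences act on line bundles, and on their trivializations, by pull-back
followed by norm. Thus the fiber of $U\mathcal M$ at $x$ is the tensor product of
the fibers of $\mathcal M$ at the points of $Ux$.

The eigenvalues of $U_p$ on cusp forms of weight two have absolute value at most
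$\sqrt p$. Hence there is a polynomial $Q\in\Z[T]$ such that $Q(p)\neq0$ and
$Q(U)$ kills $\Pic^0(X_{M'})$ for all $M'\mid M$. In Proposition
\ref{overconvergent} we will replace $Q$ by a multiple with the same properties.
Fix a square $u_0\in\Z_p^\times$ with $\psi(u_0)\neq1$, and put
$$
\mathcal T=Q(U)\,(\bt(u_0)-1),\qquad
\mathcal M_d=(\varphi,\varphi_d)^*\mathcal P\quad(d\mid SR).
$$
The bundle $(\bt(u_0)-1)\mathcal M_d$ has degree zero on both geometric
components, so $\mathcal T\mathcal M_d$ is trivial. Choose a trivialization
$\mathfrak s_d$ defined over $\Q$. The splitting $\lambda_v$ extends additively to
tensor products of fibers of $\mathcal P^{\pm1}$, and we define functions on
$X(\Qb_v)$ by
$$
\tilde\rho_{d,v}(x)=\lambda_v(\mathfrak s_d(x)),\qquad
\rho_{d,v}=e_\psi\tilde\rho_{d,v}.
$$
Two trivializations differ by a constant on each geometric component, so
$\rho_{d,v}$ does not depend on $\mathfrak s_d$. In particular it is the
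pull-back of the function defined in the same way on $X_{N_0d}$. Formula
(\ref{height}) gives
\begin{equation}\label{localsum}
[K_n:\Q]\cdot(e_\psi\mathcal TH_d)(x_n)=\sum_{v<\infty}\rho_{d,v}(Z_n).
\end{equation}

If $c$ is a cusp, then $\varphi$ and $\varphi_d$ vanish at all points of
$\mathcal Tc$. The fiber of $\mathcal P$ at $(0,0)$ is canonically
$\mathbb G_m$. Hence $\mathfrak s_d(c)$ is a number $\epsilon_d(c)\in\Qb^\times$,
and
\begin{equation}\label{cuspvalue}
\tilde\rho_{d,v}(c)=l_v(\epsilon_d(c))\quad\text{for every }v .
\end{equation}

\begin{Lem}\label{traces}
Let $\ell$ be a prime with $d\ell\mid SR$, and let $\alpha_1=V_1$ and
$\alpha_2=V_\ell$ be the two maps $X\to X_{M/\ell}$. Then
$\alpha_{1*}\rho_{d\ell,p}=\alpha_{2*}\rho_{d\ell,p}=a_\ell\,\rho_{d,p}$.
\end{Lem}

\begin{proof}
View $\varphi$ and $\varphi_d$ as morphisms on $X_{M/\ell}$, so that
$\mathcal M_{d\ell}=(\varphi\alpha_1,\varphi_d\alpha_2)^*\mathcal P$. The two group
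laws of $\mathcal P$ identify its norms along $\alpha_1$ and $\alpha_2$ with
$(\varphi,T_\ell\varphi_d)^*\mathcal P$ and $(T_\ell\varphi,\varphi_d)^*\mathcal P$.
The operator $T_\ell$ multiplies both morphisms by $a_\ell$, so both norms are
isomorphic to $\mathcal M_d^{\otimes a_\ell}$, compatibly with $\lambda_p$. The
norms commute with $\mathcal T$. They therefore carry $\mathfrak s_{d\ell}$ to
$\mathfrak s_d^{\otimes a_\ell}$, up to a constant on each component. Now apply
$e_\psi$.
\end{proof}

\subsection{Local calculations at primes away from $p$}

\begin{Prop}\label{awayp}
If $\ell\neq p$ then $\rho_{d,\ell}(Z_n)=0$.
\end{Prop}

\begin{proof}
Let $\mathcal Y$ be the Katz--Mazur model of the open part of $X$ over the maximal
unramified extension of $\Z_\ell$. It is a regular scheme. On each geometric
component, the irreducible components of the special fiber are indexed by the
type of the level structure at $\ell$ \cite[Theorem 13.4.7]{katz-mazur}. They are
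therefore preserved by the diamond operators $\bt(u^2)$.

Let $\mathcal Y'=\mathcal Y$ if $\ell\nmid N$, and let $\mathcal Y'$ be the smooth
locus if $\ell\mid N$. The morphisms $\varphi$ and $\varphi_d$ extend to morphisms
from $\mathcal Y'$ to the N\'eron model of $E$. For $\ell\mid N$ this is the
N\'eron mapping property. For $\ell\nmid N$ it holds because a rational section of
an abelian scheme over a regular base is everywhere defined \cite[\S8.4]{BLR}. By
our choice of $\pi$ the extensions land in the identity component, so
$\mathcal M_d$ extends to $\mathcal Y'$. The correspondences $U$ and $\bt(u)$ are
finite \'etale on $\mathcal Y'$, so $\mathcal T\mathcal M_d$ extends too.

The divisor of $\mathfrak s_d$ on $\mathcal Y'$ is vertical, and hence invariant
under every $\bt(u^2)$. At an integral point of $\mathcal Y'$, the value of
$\tilde\rho_{d,\ell}$ is $l_\ell$ of a local equation for this divisor. Thus
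$\rho_{d,\ell}$ vanishes at all integral points of $\mathcal Y'$.

CM points are integral points of $\mathcal Y$. If $\ell\mid N$ then $\ell$ splits
in $K$. The points of $Z_n$ then have ordinary reduction, and their level
subgroups at $\ell$ are \'etale or multiplicative, so they lie in the smooth
locus.
\end{proof}

\subsection{Local calculations at $p$}\label{ss:atp}

Let $L$ be a finite extension of $\Q_p$ containing the field of definition of
$\varsigma_p$, the $p^m$th roots of unity, and the values of $\psi$ and of all
characters modulo $N_0$. For small rational $r\ge0$, let $X[r]\subset X_L$ be the
affinoid on which the Hasse invariant has valuation at most $r$ and the level
subgroup of order $p^{2m}$ is canonical. Define $X_{M'}[r]$ in the same way. We
use the following standard facts \cite{katz,coleman}.

The $X[r]$ with $r>0$ are cofinal among the strict neighborhoods of $X[0]$. They
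are stable under $U$, under $\bt(u)$, and under correspondences away from $p$.
For $r>0$ the operator $U$ on $\co(X[r])$ is compact. The affinoid $X[0]$ has two
connected components, and the reduction of each is an irreducible Igusa curve. On
each of them the supremum norm is therefore multiplicative, and is computed by the
$q$-expansion. Finally $X[0]$ is stable under $\bn(p^{-m})$. Indeed, at infinite
level it comes from the ordinary points at which the line spanned by $(0,1)$ is
the Tate module of the formal group, and upper triangular matrices preserve this
line.

\begin{Prop}\label{overconvergent}
For a suitable $Q$ and all small $r>0$, the functions $\rho_{d,p}$ are rigid
analytic on $X[r]$. For a cusp $c$ of $X[0]$, the number $\ord_p\epsilon_d(c)$
depends only on the geometric component of $c$.
\end{Prop}

\begin{proof}
The series $F=\sum_{p\nmid n}a_nq^n/n$ is the $p$-adic limit of the series
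$(q\,d/dq)^{(p-1)p^j-1}f$. It is therefore a $p$-adic modular form of weight $0$
\cite{serre-padic,katz}, that is, a function on $X[0]$, and its norm is at most
$1$. Near the cusp $[\infty,1]$ we have $\varphi=\exp_E(c_\pi pF)$. By
connectedness and invariance under $\bt(u)$, this identity holds on all of $X[0]$.

It follows that $\varphi$, and hence each $\varphi_d$, maps $X[0]$ into a disc
strictly smaller than $\mathbb D$. So these morphisms map $X[r]$ into $\mathbb D$
for small $r>0$, and $\varsigma_p(\varphi,\varphi_d)$ trivializes $\mathcal M_d$
over $X[r]$. Thus
$$
\mathfrak s_d=\Sigma\cdot\mathcal T\varsigma_p(\varphi,\varphi_d),\qquad
\tilde\rho_{d,p}=\log_p\Sigma
$$
for a unit $\Sigma$ on $X[r]$. A unit has constant absolute value on each
component of $X[0]$. Since $\epsilon_d(c)=\Sigma(c)$, this proves the second claim.

On one component write $\Sigma=\gamma\Sigma_0$ with $\gamma\in L^\times$ and
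$|\Sigma_0|=1$. The multiplicative action of $U$ on $q$-expansions satisfies
$$
(U\Sigma_0)(q)=\prod_{\zeta^p=1}\Sigma_0(\zeta q^{1/p})\equiv\Sigma_0(q^{1/p})^p
$$
modulo the maximal ideal of $\co_L$. If the residue field of $L$ has $p^k$
elements, it follows that $U^k\Sigma_0\equiv\Sigma_0$. Replace $Q$ by
$(T^k-1)Q$, which is still nonzero at $p$, and replace $\mathfrak s_d$ by
$U^k\mathfrak s_d/\mathfrak s_d$. On each component of $X[0]$ the new $\Sigma$ is a
constant times a function $\Sigma_1$ with $\sup|\Sigma_1-1|<1$. This inequality
persists on $X[r]$ after decreasing $r$, and then $\log_p\Sigma$ is analytic on
$X[r]$.
\end{proof}

\begin{Lem}\label{approach}
For each small $r>0$, the divisor $Z_n$ is supported in $X[r]$ for all large $n$.
\end{Lem}

\begin{proof}
A point of $Z_n$ is a curve with CM by $\co_n$, whose level subgroup at $p$ is the
kernel of the isogeny to a curve with CM by $\co_{n-2m}$. If $p$ splits in $K$,
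the curve is ordinary and this subgroup is canonical, by Serre--Tate theory.
Otherwise the Hasse invariant of a curve with CM by $\co_n$, $n\ge1$, has
valuation $p^{1-n}/(p+1)$ if $p$ is inert and $p^{-n}/2$ if $p$ is ramified; see
\cite[\S4]{HMR} or \cite[\S3]{andreatta-iovita}. Dividing by a noncanonical
subgroup of order $p$ divides this valuation by $p$ \cite[\S3.10]{katz}. So the
isogenies which lower the conductor are the canonical ones.
\end{proof}

\section{The Eisenstein component}

Throughout this section $r>0$ is small, and $Z=Z_{n_0}$ for some $n_0\geq 2m$ so
large that $Z$ is supported in $X[r]$.

\subsection{The eigenvalue $p$}

Let $\mathcal B(M')$ be the Banach space of analytic $\psi$-functions on
$X_{M'}[r]$, and let $\mathcal I(M')$ be the generalized eigenspace of $U$ for the
eigenvalue $p$. Since $U$ is compact, $\mathcal I(M')$ is finite dimensional, and
the Riesz projector $\pr:\mathcal B(M')\to\mathcal I(M')$ is a limit of
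polynomials in $U$; see \cite{serre-compact} or \cite[\S3]{buzzard}. These
projectors commute with all continuous maps that commute with $U$.

The cusps in $X_{M'}[0]$ are the points $[\infty,g\,\bt(u)]$ with
$g\in\GL_2(\A_f^p)$ and $u\in\Z_p^\times$. We call $g\mapsto\rho([\infty,g])$ the
\emph{constant term} of a $\psi$-function $\rho$. Decomposing under left
translation by $\bt(\widehat\Z^\times)$ shows that the constant term lies in
$$
\bigoplus_\mu I_\mu^{\,\mathcal U_0(M')}.
$$
Here $\mu$ runs over the Dirichlet characters with restriction $\psi$ to
$\Z_p^\times$. The space $I_\mu=\bigotimes_{\ell\neq p}I_{\mu,\ell}$ consists of the
smooth functions on $\mathrm{PGL}_2(\A_f^p)$ with
$\phi(\bn(x)\bt(y)g)=\mu(y)\phi(g)$. A nonzero summand requires the square of the
prime-to-$p$ conductor of $\mu$ to divide $M$. Hence only the characters
$\mu=\psi\kappa$, with $\kappa$ a character modulo $N_0$, occur. The operator $U$
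acts on the $\mu$-summand by $p\mu_p$. For $\ell\nmid M'p$, the operator $T_\ell$
acts on it by
$$
t_\ell(\mu)=\ell\mu_\ell+\mu_\ell^{-1}.
$$
The map $x\mapsto\ell x+x^{-1}$ is injective on roots of unity, so these
eigenvalues separate the summands.

\begin{Prop}\label{injective}
For almost all $\psi$, the constant term is injective on $\mathcal I(M')$ for every
$M'\mid M$.
\end{Prop}

\begin{proof}
The kernel is stable under $U$. If it is nonzero it contains a function
$\rho\ne0$ with $U\rho=p\rho$. Restricted to one component of $X[0]$, this is a
nonzero cuspidal $p$-adic modular form which is fixed by $U_p$. Its weight is the
character $\psi^{\pm2}$ of $\Z_p^\times$, the sign depending on conventions.

Fix a tame level $\Gamma_1(M'')$ with $M\mid M''$, $p\nmid M''$ and $M''\geq5$. We
use Hida's theorem \cite{hida1,hida2,boxer-pilloni} in the following form. There
is a finite projective $\Z_p[[\Z_p^\times]]$-module with an operator $U_p$, whose
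specialization at any character is dual to the space of ordinary cuspidal $p$-adic
forms of that weight. In integer weight $k\geq3$ these forms are classical, of
level $M''p$.

The classical eigenvalues have complex absolute value $p^{(k-1)/2}$ or
$p^{(k-2)/2}$, so none of them is $1$. Hence $\det(U_p-1)$ is nonzero in each local
factor of $\Z_p[[\Z_p^\times]]$, and it vanishes at only finitely many characters.
\end{proof}

From now on $\psi$ satisfies Proposition \ref{injective}. Then
$\mathcal I(M')=\bigoplus_\mu\mathcal I_\mu(M')$, where $\mathcal I_\mu(M')$ consists
of the functions with constant term in $I_\mu$. Let $\rho_{d,\mu}$ be the component
of $\pr\,\rho_{d,p}$ in $\mathcal I_\mu(M)$, and put
$$
C_\mu(d)=\rho_{d,\mu}(Z).
$$

\begin{Prop}\label{auxiliary}
If $\ell$ is a prime with $d\ell\mid SR$, then
$$
C_\mu(d\ell)=\beta_\ell(\mu)\,C_\mu(d),\qquad\text{where}\quad
\beta_\ell(\mu)=\frac{2a_\ell}{\ell+1+t_\ell(\mu)} .
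$$
\end{Prop}

\begin{proof}
Write $t=t_\ell(\mu)$. We have
$\ell+1\pm t=(1\pm\mu_\ell)(\ell\pm\mu_\ell^{-1})\ne0$, since $\mu_\ell^2\neq1$. In
the notation of Lemma \ref{traces}, $\alpha_{i*}\alpha_j^*$ equals $\ell+1$ if
$i=j$ and $T_\ell$ otherwise. The Iwahori-fixed subspace of $I_{\mu,\ell}$ has
dimension two, and $(\ell+1)^2\neq t^2$. Hence $(\alpha_{1*},\alpha_{2*})$ is
injective on this subspace. By Proposition \ref{injective} it is then injective on
$\mathcal I_\mu(M)$.

View $\rho_{d,\mu}$ as an element of $\mathcal I_\mu(M/\ell)$. By Lemma
\ref{traces}, the two functions
$$
\rho_{d\ell,\mu}\qquad\text{and}\qquad
\frac{a_\ell}{\ell+1+t}\,(\alpha_1^*\rho_{d,\mu}+\alpha_2^*\rho_{d,\mu})
$$
both have image $a_\ell\rho_{d,\mu}$ under each $\alpha_{i*}$. So they are equal.
Evaluate on $Z$ and use (\ref{Zrelations}).
\end{proof}

\subsection{An Eisenstein series}

\begin{Prop}\label{eisenstein}
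There is an $\mathcal E\in\mathcal I_\psi(1)$ with $\mathcal E([\infty,1])\neq0$ and
$\mathcal E(Z)\neq0$.
\end{Prop}

\begin{proof}
Let $\zeta=e^{2\pi i/p^m}$. For $j\in(\Z/p^m\Z)^\times$ consider the Siegel function
$$
\mathfrak g_j=q^{1/12}(1-\zeta^j)\prod_{k\ge1}(1-\zeta^jq^k)(1-\zeta^{-j}q^k).
$$
A power of $\mathfrak g_j$ is a modular unit for $\Gamma_1(p^m)$, and the diamond
operators permute these units by multiplying the index. For $v=p,\infty$ put
$$
\mathcal E_v=\sum_j\psi(j)^{-2}\,l_v(\mathfrak g_j/\mathfrak g_1)
$$
on the component of $[\infty,1]$ in the curve of tame level one. The operator
$\bt(u^2)$ replaces $j$ by $ju$, so $\mathcal E_v$ extends uniquely to a
$\psi$-function.

The quotient $\mathfrak g_j/\mathfrak g_1$ has no zero or pole at the cusps of
$X[0]$, and its $q$-expansion is congruent to the constant $j$. So for small $r$ it
has absolute value $1$ on its component of $X[r]$, and $\mathcal E=\mathcal E_p$ is
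analytic on $X[r]$. For $n\geq1$ the coefficient of $q^n$ in $\mathcal E$ is a fixed
multiple of $\sum_{k\mid n}\psi(k)^2/k$, the sum being over $k$ prime to $p$. This
is unchanged when $n$ is replaced by $pn$, so $U\mathcal E=p\mathcal E$. In tame
level one only $\mu=\psi$ occurs, and so $\mathcal E\in\mathcal I_\psi(1)$.

Both $\mathcal E_v([\infty,1])$ and $\mathcal E_v(Z)$ have the form
$\sum\gamma_il_v(x_i)$, with algebraic $\gamma_i$ and $x_i$ independent of $v$ and
with $\ord_px_i=0$. By Lemma \ref{baker} it suffices to show that they are nonzero
for $v=\infty$. The first is $\sum\psi(j)^{-2}\log|1-\zeta^j|$, a nonzero multiple
of $L(1,\psi^2)$.

For the second, define a Schwartz function $\Phi=\prod\Phi_\ell$ on $\A_f^2$ as
follows. For $\ell\neq p$ it is the characteristic function of $\Z_\ell^2$. At $p$
it is $\Phi_p(c,d)=\psi(c)^2$ on $\Z_p^\times\times\Z_p$ and $0$ elsewhere. For
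$z=x+iy$ put
$$
\mathrm{Eis}([z,g],s)=\psi(\det g)^{-1}|\det g|^s
\sum_{0\ne(c,d)\in\Q^2}\Phi((c,d)g)\frac{y^s}{|cz+d|^{2s}} .
$$
This is a $\psi$-function. Kronecker's second limit formula
\cite[Chapter 20]{lang} states that $-2\pi\log|\mathfrak g_j(z)|$ is the value at
$s=1$ of $\sum'\zeta^{jc}y^s|cz+d|^{-2s}$. Since $\psi^2$ is primitive,
$\mathcal E_\infty$ is a nonzero multiple of $\mathrm{Eis}(\cdot,1)$.

Complex conjugation on $X(\C)$ is $[z,g]\mapsto[-\bar z,\bt(-1)g]$. It preserves
$\mathrm{Eis}$ because $\psi$ is even. Hence, with $n=n_0$, we have
$\mathrm{Eis}(Z,s)=2\sum_{\sigma\in G_n}\mathrm{Eis}(x_n^\sigma,s)$. Identify $\Q^2$
with $K$ and unfold. Up to a nowhere vanishing entire factor, this becomes
$$
\sum_{\tau\in\A_{K,f}^\times/\widehat\co_n^\times}
\psi(\Nm\tau)^{-1}\,|\Nm\tau|^s\,\Phi(\tau g_n).
$$
At $\ell\ne p$ the function $\Phi_\ell(\tau g_\ell)$ is the characteristic function
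of $\co_{K,\ell}$. At $p$ the function $\Phi_p(\tau\bt(p^n))$ is supported on the
single coset $p^{-n}\theta\co_{n,p}^\times$. So the sum is a nonzero exponential
factor times $L(s,\psi^{-1})L(s,\psi^{-1}\eta)$, where $\eta$ is the quadratic
character of $K$. This is finite and nonzero at $s=1$.
\end{proof}

\subsection{The archimedean calculation}

It remains to compute the constant term of $\rho_{1,\psi}$. For $v=p,\infty$ and
$g\in\GL_2(\A_f^p)$ put
$$
\phi_v(g)=\int_{\widehat\Z^\times}\psi(w)^{-1}\,
\tilde\rho_{1,v}([\infty,\bt(w)g])\,dw .
$$
This is the $I_\psi$-component of the constant term of $\rho_{1,v}$, and it is
fixed by $\mathcal U_0(N_0)$. Since $U$ acts on $I_\psi$ by $p$, the function
$\phi_p$ is the constant term of $\rho_{1,\psi}$.

Let $\Pi$ be the unitary automorphic representation generated by $f$, and let
$W_\ell$ be the Whittaker newvector of $\Pi_\ell$, so that
$W_\ell(\bt(\ell^k))=a_{\ell^k}\ell^{-k}$ for $k\geq0$. For $\ell\mid N_0$ and
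$g\in\GL_2(\Q_\ell)$ define
$$
B_\ell(g,x)=\int_{\Q_\ell^\times}|W_\ell(\bt(w)g)|^2\,x^{-\ord_\ell w}\,d^\times w .
$$
Since $\Pi_\ell$ is tempered, this converges and is holomorphic for
$|x|>\ell^{-1/2}$. It does not depend on $\psi$.

\begin{Prop}\label{archimedean}
There is a constant $C\ne0$ such that, for all
$g\in\prod_{\ell\mid N_0}\GL_2(\Z_\ell)$,
$$
\phi_\infty(g)=C\prod_{\ell\mid N_0}B_\ell(g_\ell,\psi_\ell).
$$
\end{Prop}

\begin{proof}
For any $g\in\GL_2(\A_f)$, the map $z\mapsto\varphi([z,g])$ lifts to the universal
cover of $E(\C)$ as
$$
\tilde\varphi(z,g)=\sum_{\nu\in\Q_{>0}}W(\bt(\nu)g)\,e^{2\pi i\nu z}.
$$
The same holds for $\varphi_1$, with a function $W'$ in place of $W$. Both $W$ and
$W'$ are products of local Whittaker functions, equal to $W_\ell$ at $\ell\ne p$.
By the definitions of $\varphi$ and $\varphi_1$, their factors at $p$ take the
values
$$
c_\pi p\,\mathbf 1_{\Z_p^\times}(w)\qquad\text{and}\qquad
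c_\pi p\,\mathbf e(w/p^m)\mathbf 1_{\Z_p^\times}(w)
$$
at $\bt(w)$. Here $\mathbf e$ is an additive character of $\Q_p$ with kernel $\Z_p$.
The function $\Omega=\mathrm{Re}(W\overline{W'})$ is left invariant under
$\bn(\A_f)$, and $\mathcal T$ acts on it by right translations.

Divide $\mathfrak s_1$ by
$\mathcal T\varsigma_\infty(\tilde\varphi,\tilde\varphi_1)$. For a suitable period
$b$, the quotient is a nowhere vanishing holomorphic function of $e^{2\pi iz/b}$ on
the unit disc, and its value at $0$ is $\epsilon_1([\infty,g])$. By the mean value
property of harmonic functions, the average of
$\tilde\rho_{1,\infty}([x+iy,g])$ over $x$ is
$$
\log|\epsilon_1([\infty,g])|+
c_\infty\sum_\nu(\mathcal T\Omega)(\bt(\nu)g)\,e^{-4\pi\nu y}.
$$
The function $\tilde\rho_{1,\infty}$ is continuous on the compact curve $X(\C)$,
and long closed horocycles are equidistributed \cite{sarnak}. So as $y\to0$ this
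average tends to a limit which depends only on the geometric component.

Now take $g$ as in the statement, replace it by $\bt(w)g$, and integrate against
$\psi(w)^{-1}$ over $\widehat\Z^\times$. The limit integrates to zero, because
$\psi^2\ne1$. Suppose that a series $\sum c_\nu e^{-4\pi\nu y}$ has a limit as
$y\to0$, and that $\sum c_\nu\nu^{-s}$ converges absolutely for $s>0$. Taking the
Mellin transform shows that the Dirichlet series has the same limit as $s\to0^+$.
Our coefficients are $O(\nu^{-1+\varepsilon})$, so this applies. With
(\ref{cuspvalue}) it gives
$$
\phi_\infty(g)=-c_\infty\lim_{s\to0^+}\int_{\A_f^\times}
(\mathcal T\Omega)(\bt(w)g)\,\psi(w)^{-1}|w|^s\,d^\times w .
$$

By a change of variables, $\mathcal T$ contributes the factor
$Q(p^{1+s})(\psi(u_0)-1)$, which is nonzero at $s=0$. The remaining integral is an
Euler product. The factor at $p$ is a nonzero multiple of
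$$
\int_{\Z_p^\times}\psi(w)^{-1}\,\mathrm{Re}\,\mathbf e(w/p^m)\,dw ,
$$
which is nonzero because $\psi$ is even and primitive. The factor at
$\ell\mid N_0$ tends to $B_\ell(g_\ell,\psi_\ell)$. The other factors have product
$$
\frac{L^{(N_0p)}(1+s,\Pi\times\Pi\otimes\psi^{-1})}{L^{(N_0p)}(2+2s,\psi^{-2})}.
$$
Since $\psi^2\neq1$ we have $\Pi\not\cong\Pi\otimes\psi$. The numerator is therefore
holomorphic \cite{jacquet-shalika} and nonzero \cite{shahidi} at $s=0$.
\end{proof}

\begin{Thm}\label{mainterm}
For almost all $\psi$ we have $C_\psi(1)\neq0$.
\end{Thm}

\begin{proof}
Let $\ell\mid N_0$ and $k=\ord_\ell N_0$. Consider functions $\phi$ on
$\mathrm{PGL}_2(\Q_\ell)$ which are fixed by $\mathcal U_0(\ell^k)$ and satisfy
$\phi(\bn(b)\bt(y)g)=x^{\ord_\ell y}\phi(g)$. Such a function is determined by its
values at $\bar\bn(\ell^j)$ for $0\le j\le k$, the last of which equals $\phi(1)$.
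Define
$$
J_x(\phi)=\frac{x}{1-x}\,\phi(\bar\bn(1))+\sum_{j=0}^{k-1}x^j\phi(\bar\bn(\ell^j))
+\frac{x^k}{1-x}\,\phi(1).
$$
For $|x|<1$ this equals $\sum_{j\in\Z}x^j\phi(\bar\bn(\ell^j))$.

Let $\phi^\circ$ be the spherical function with $\phi^\circ(1)=1$, and let
$\phi^{(i)}$ be its right translate by $\bt(\ell^{-i})$, for $0\le i\le k$. Then
$\phi^{(i)}(\bar\bn(\ell^j))=x^{|j-i|-j}$. Hence the $\phi^{(i)}$ form a basis when
$x^2\neq1$, and
$$
J_x(\phi^{(i)})=\frac{1+x}{1-x}\qquad\text{for every }i.
$$
Let $J=\bigotimes_{\ell\mid N_0}J_{\psi_\ell}$, a functional on
$I_\psi^{\mathcal U_0(N_0)}$ with algebraic coefficients.

It follows from Propositions \ref{injective} and \ref{eisenstein} that
$\rho_{1,\psi}=\sum_{d\mid N_0}\gamma_d\,\mathcal E\circ V_d$ for some
$\gamma_d\in L$. By (\ref{Zrelations}) and the last formula,
$$
C_\psi(1)=\mathcal E(Z)\sum_d\gamma_d,\qquad
J(\phi_p)=\mathcal E([\infty,1])\prod_{\ell\mid N_0}
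\frac{1+\psi_\ell}{1-\psi_\ell}\cdot\sum_d\gamma_d .
$$
So it suffices to prove that $J(\phi_p)\neq0$.

By (\ref{cuspvalue}), for $v=p,\infty$ the number $J(\phi_v)$ is a linear
combination of the $l_v(\epsilon_1(c))$, for cusps $c$ of $X[0]$. The coefficients
are algebraic and independent of $v$. The same combination of the
$\ord_p\epsilon_1(c)$ vanishes, by Proposition \ref{overconvergent} and because
$\psi^2\neq1$. By Lemma \ref{baker} it suffices to prove that
$J(\phi_\infty)\neq0$.

Proposition \ref{archimedean} gives
$$
J(\phi_\infty)=C\prod_{\ell\mid N_0}j_\ell(\psi_\ell),\qquad
j_\ell(x)=J_x\big(B_\ell(\cdot,x)\big).
$$
The function $j_\ell$ is independent of $\psi$ and meromorphic for
$|x|>\ell^{-1/2}$. It is positive for real $x$ with $\ell^{-1/2}<x<1$, since the
coefficients of $J_x$ are then positive, $B_\ell(g,x)\ge0$, and $B_\ell(1,x)>0$.
Hence $j_\ell$ has finitely many zeros on the unit circle. By (\ref{generic}),
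$j_\ell(\psi_\ell)\neq0$ for almost all $\psi$.
\end{proof}

\section{Nonvanishing of heights}

\subsection{Heegner points of large conductor}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that $h(\chi)=0$ for all but finitely many $\chi$ with
$\chi|_{\Delta_0}=\delta$. Choose $\psi$ satisfying Proposition \ref{injective}
and Theorem \ref{mainterm}, and such that $\beta_\ell(\psi)\neq\pm1$ for every
$\ell\mid R$. The last condition excludes finitely many values of $\psi_\ell$, so
it holds for almost all $\psi$ by (\ref{generic}). Choose $Q$ and $r$ as in
Propositions \ref{overconvergent} and \ref{eisenstein}. Then choose $n_0\geq2m$ so
large that $Z=Z_{n_0}$ is supported in $X[r]$, which is possible by Lemma
\ref{approach}, and that the hypothesis of Proposition \ref{vanishing} holds for
all $n\geq n_0$.

For $d\mid S$ put
$$
\rho^{(d)}=\sum_{d'\mid R}\delta(\Fr_{d'})\,\rho_{dd',p}\in\mathcal B(M).
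$$
Let $n\geq n_0$. By Lemma \ref{CM}(c), the number $(e_\psi\mathcal TH_{dd'})(x_n)$ is
a linear combination of values $H_{dd'}(x\bt(u))$, with $x$ in $Z_{n'}$ and
$n'\geq n$. The coefficients do not depend on $d$ or $d'$. So Proposition
\ref{vanishing}, formula (\ref{localsum}) and Proposition \ref{awayp} give
$\rho^{(d)}(Z_n)=0$. By (\ref{Zrelations}) this says that
$$
(U^k\rho^{(d)})(Z)=0\qquad\text{for all }k\ge0.
$$
Evaluation on $Z$ is continuous and $\pr$ is a limit of polynomials in $U$, so
$(\pr\,\rho^{(d)})(Z)=0$. By Proposition \ref{auxiliary},
\begin{equation}\label{relation}
\sum_\mu C_\mu(1)\prod_{\ell\mid R}\big(1+\delta(\Fr_\ell)\beta_\ell(\mu)\big)
\prod_{\ell\mid d}\beta_\ell(\mu)=0\qquad\text{for every }d\mid S .
\end{equation}

Taking a linear combination of these relations, we may replace the last product by
$$
\prod_{\kappa\neq1}\big(\beta_{\ell_\kappa}(\mu)-\beta_{\ell_\kappa}(\psi\kappa)\big).
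$$
This vanishes for $\mu=\psi\kappa$ with $\kappa\ne1$. It is nonzero for
$\mu=\psi$, because $a_{\ell_\kappa}\neq0$ and
$t_{\ell_\kappa}(\psi)\ne t_{\ell_\kappa}(\psi\kappa)$. The product over
$\ell\mid R$ in (\ref{relation}) is also nonzero for $\mu=\psi$. Hence
$C_\psi(1)=0$, contrary to Theorem \ref{mainterm}.
\end{proof}

\subsection{The $\Lambda$-adic height}

Assume now that $E$ has good ordinary reduction at $p$, and use the canonical
height.

\begin{proof}[Proof of Theorem \ref{thmB}]
We recall the construction of $\LH$ from \cite{perrin-riou,howard-iwasawa}, since
we need it for all $K$. For $n\ge1$ we have
$\mathrm{Tr}_{K_{n+1}/K_n}P_{n+1}=a_pP_n-P_{n-1}$. So the points
$$
z_n=\alpha^{-n}(P_n-\alpha^{-1}P_{n-1})\in E(K_n)\otimes\Z_p
$$
are compatible under traces, and the elements
$$
\mathcal L_n=[K_n:\Q]\sum_{\sigma\in G_n}\langle z_n,z_n^\sigma\rangle\,\sigma
\in\Q_p[G_n]
$$
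are compatible under the projections $G_{n+1}\to G_n$.

The residue fields of $K_n$ above $p$ have bounded size, and $K_n/\Q$ is
unramified at the primes dividing $N$. Hence there is an integer $b\geq1$,
independent of $n$, such that $bE(K_n)$ lies in the formal group at all places
above $p$ and in the identity component at all other finite places. For two points
of $bE(K_n)$, each place of $K_n$ contributes to the double sum in (\ref{height})
the $p$-adic logarithm of an element of $\Q_p^\times$. Therefore
$b^2\mathcal L_n\in\Z_p[G_n]$, and we set $\LH=\varprojlim\mathcal L_n$. If $\chi$
has conductor $p^n$ with $n\geq2$, then $\chi(\LH)=2\alpha^{-2n}h(\chi)$.

Given $\delta$, Theorem \ref{thmA} provides such a $\chi$ with
$\chi|_{\Delta_0}=\delta$ and $\chi(\LH)\neq0$. On the branch of $\chi$ the element
$\LH$ is then a nonzero power series in one variable with bounded coefficients. By
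Weierstrass preparation it has finitely many zeros. We obtain $|\Delta_0|$ distinct
branches in this way. For large $n$ each contains $[K_n:K]/|\Delta|$ characters of
$G_n$, which gives the bound on the rank.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Under these hypotheses, \cite[Theorem B]{howard-iwasawa} states that
$\mathcal L_{f,1}$ equals $\LH$ times a nonzero constant and an element of
$G_\infty$. So $\chi(\mathcal L_{f,1})\neq0$ whenever $\chi(\LH)\neq0$. For such
$\chi$ of conductor at least $p^2$ the point $P_\chi$ is nonzero, and the
$\chi$-eigenspace of the Mordell--Weil group is a line by \cite{nekovar}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
By Theorem \ref{thmB} it suffices to show that $\Delta=\Delta_0$. The kernel of the
map from $G_\infty$ to the class group is
$G'=\co_{K,p}^\times/\Z_p^\times\co_K^\times$. Write $K=\Q(\sqrt{-D_0})$ with $D_0$
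squarefree. By genus theory the class group is generated, in all the cases listed,
by the ramified primes. If $p$ is ramified, the prime above $p$ may be omitted
because $(\sqrt{-D_0})$ is principal. So $\Delta_0$ surjects onto the class group,
and it remains to see that it contains the torsion of $G'$.

If $p\geq5$ is ramified then $G'\cong\Z_p$. In the other cases $p$ splits, and
$x\mapsto x/\bar x$ identifies $G'$ with $\Z_3^\times$, $\Z_5^\times/\{\pm1\}$ or
$\Z_7^\times/\mu_3$. The torsion subgroup has order two. It is generated by the
Artin symbol of $(1+i)$ if $K=\Q(i)$, and by that of $(\sqrt{-D_0})$ otherwise.
These symbols lie in $\Delta_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{agboola-howard}
A.~Agboola and B.~Howard. Anticyclotomic Iwasawa theory of CM elliptic curves.
With an appendix by K.~Rubin. \emph{Ann. Inst. Fourier} 56, 2006.

\bibitem{andreatta-iovita}
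F.~Andreatta and A.~Iovita. Katz type $p$-adic $L$-functions for primes $p$
non-split in the CM field. arXiv:1905.00792.

\bibitem{BBM}
J.~Balakrishnan, A.~Besser, and J.~S. M\"uller. Quadratic Chabauty: $p$-adic
heights and integral points on hyperelliptic curves. \emph{J. Reine Angew. Math.}
720, 2016.

\bibitem{BCS}
J.~Balakrishnan, M.~\c{C}iperiani, and W.~Stein. $p$-adic heights of Heegner
points and $\Lambda$-adic regulators. \emph{Math. Comp.} 84, 2015.

\bibitem{BDP}
M.~Bertolini, H.~Darmon, and K.~Prasanna. Generalized Heegner cycles and $p$-adic
Rankin $L$-series. \emph{Duke Math. J.} 162, 2013.

\bibitem{bertrand}
D.~Bertrand. Propri\'et\'es arithm\'etiques de fonctions th\^eta \`a plusieurs
variables. In \emph{Number theory, Noordwijkerhout 1983}, Lecture Notes in Math.
1068. Springer, 1984.

\bibitem{BLR}
S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud. \emph{N\'eron models}. Springer, 1990.

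\bibitem{boxer-pilloni}
G.~Boxer and V.~Pilloni. Higher Hida and Coleman theories on the modular curve.
\emph{\'Epijournal G\'eom. Alg\'ebrique} 6, 2022.

\bibitem{brumer}
A.~Brumer. On the units of algebraic number fields. \emph{Mathematika} 14, 1967.

\bibitem{burungale-disegni}
A.~Burungale and D.~Disegni. On the non-vanishing of $p$-adic heights on CM
abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions.
\emph{Ann. Inst. Fourier} 70, 2020.

\bibitem{buzzard}
K.~Buzzard. Eigenvarieties. In \emph{$L$-functions and Galois representations}.
Cambridge Univ. Press, 2007.

\bibitem{coleman}
R.~Coleman. $p$-adic Banach spaces and families of modular forms.
\emph{Invent. Math.} 127, 1997.

\bibitem{cornut}
C.~Cornut. Mazur's conjecture on higher Heegner points. \emph{Invent. Math.} 148,
2002.

\bibitem{edixhoven-lido}
B.~Edixhoven and G.~Lido. Geometric quadratic Chabauty.
\emph{J. Inst. Math. Jussieu} 22, 2023.

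\bibitem{HMR}
S.~Herrero, R.~Menares, and J.~Rivera-Letelier. $p$-adic distribution of CM points
and Hecke orbits I: Convergence towards the Gauss point.
\emph{Algebra Number Theory} 14, 2020.

\bibitem{hida1}
H.~Hida. Iwasawa modules attached to congruences of cusp forms.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 19, 1986.

\bibitem{hida2}
H.~Hida. Control theorems of coherent sheaves on Shimura varieties of PEL type.
\emph{J. Inst. Math. Jussieu} 1, 2002.

\bibitem{howard-iwasawa}
B.~Howard. The Iwasawa theoretic Gross--Zagier theorem. \emph{Compos. Math.} 141,
2005.

\bibitem{howard-twisted}
B.~Howard. Twisted Gross--Zagier theorems. \emph{Canad. J. Math.} 61, 2009.

\bibitem{jacquet-shalika}
H.~Jacquet and J.~Shalika. On Euler products and the classification of automorphic
forms II. \emph{Amer. J. Math.} 103, 1981.

\bibitem{katz}
N.~Katz. $p$-adic properties of modular schemes and modular forms. In
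\emph{Modular functions of one variable III}, Lecture Notes in Math. 350.
Springer, 1973.

\bibitem{katz-mazur}
N.~Katz and B.~Mazur. \emph{Arithmetic moduli of elliptic curves}. Princeton Univ.
Press, 1985.

\bibitem{kobayashi}
S.~Kobayashi. The $p$-adic Gross--Zagier formula for elliptic curves at
supersingular primes. \emph{Invent. Math.} 191, 2013.

\bibitem{lang}
S.~Lang. \emph{Elliptic functions}. Second edition. Springer, 1987.

\bibitem{mazur-rubin}
B.~Mazur and K.~Rubin. Elliptic curves and class field theory. In
\emph{Proceedings of the ICM (Beijing, 2002)}, Vol.~II.

\bibitem{mazur-tate}
B.~Mazur and J.~Tate. Canonical height pairings via biextensions. In
\emph{Arithmetic and geometry}, Vol.~I. Birkh\"auser, 1983.

\bibitem{nekovar}
J.~Nekov\'a\v{r}. The Euler system method for CM points on Shimura curves. In
\emph{$L$-functions and Galois representations}. Cambridge Univ. Press, 2007.

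\bibitem{perrin-riou}
B.~Perrin-Riou. Fonctions $L$ $p$-adiques, th\'eorie d'Iwasawa et points de
Heegner. \emph{Bull. Soc. Math. France} 115, 1987.

\bibitem{ricotta-vidick}
G.~Ricotta and T.~Vidick. Hauteur asymptotique des points de Heegner.
\emph{Canad. J. Math.} 60, 2008.

\bibitem{sarnak}
P.~Sarnak. Asymptotic behavior of periodic orbits of the horocycle flow and
Eisenstein series. \emph{Comm. Pure Appl. Math.} 34, 1981.

\bibitem{schneider}
P.~Schneider. $p$-adic height pairings II. \emph{Invent. Math.} 79, 1985.

\bibitem{serre-compact}
J.-P. Serre. Endomorphismes compl\`etement continus des espaces de Banach
$p$-adiques. \emph{Publ. Math. IH\'ES} 12, 1962.

\bibitem{serre-padic}
J.-P. Serre. Formes modulaires et fonctions z\^eta $p$-adiques. In
\emph{Modular functions of one variable III}, Lecture Notes in Math. 350.
Springer, 1973.

\bibitem{serre-cheb}
J.-P. Serre. Quelques applications du th\'eor\`eme de densit\'e de Chebotarev.
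\emph{Publ. Math. IH\'ES} 54, 1981.

\bibitem{shahidi}
F.~Shahidi. On certain $L$-functions. \emph{Amer. J. Math.} 103, 1981.

\bibitem{templier}
N.~Templier. A nonsplit sum of coefficients of modular forms.
\emph{Duke Math. J.} 157, 2011.

\bibitem{vatsal1}
V.~Vatsal. Uniform distribution of Heegner points. \emph{Invent. Math.} 148, 2002.

\bibitem{vatsal2}
V.~Vatsal. Special values of anticyclotomic $L$-functions. \emph{Duke Math. J.}
116, 2003.

\end{thebibliography}

\end{document}
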